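\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\title[Asymptotic stability of solitary solutions to Euler]{Asymptotic stability and collisions of solitary solutions to the Euler equations in a channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time-dependent two-dimensional Euler equations in an infinite channel, near a concave shear flow which is at rest at both walls and has constant vorticity next to them. The shear may be smooth or piecewise linear. If the two wall vorticities differ in magnitude, then small solitary waves travel upstream. We prove that these waves are nonlinearly asymptotically stable and that they survive collisions. More precisely, if localised initial data lie near a rescaled $N$-soliton of the Korteweg--de Vries equation and leave the vorticity next to the walls undisturbed, then in an upstream region the solution converges exponentially to a sum of $N$ exact solitary waves. The vorticity need only be bounded, and no assumption is made about the solution at positive times.
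\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic question about two-dimensional ideal fluids is which structures remain after a long time. Near certain shear flows in a periodic channel, the answer is another shear flow \cite{BM,IJ,MZ}. In an infinite channel, a perturbation may simply be swept downstream \cite{GL}. Nearby travelling waves show that there are other possibilities \cite{LZ}, but the existence of such a wave does not tell us whether any other solution converges to it.

Matthies, Sewell and Wheeler \cite{MSW}, who give the understanding of end states as one of their motivations, constructed solitary waves on the interface between two layers of constant vorticity in a channel. To leading order, the interface is a soliton of the Korteweg--de Vries (KdV) equation. It is natural to ask whether the waves also behave like solitons: do they attract nearby solutions, and do they re-emerge after colliding? A long-wave approximation cannot answer this, since it holds only for a finite time. Moreover, nothing is known to prevent a perturbed interface from overturning and forming filaments.

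We answer both questions affirmatively when the background flow is at rest at both walls. The proof never parametrises the perturbed interface, and it applies equally to an infinite-dimensional family of background flows which includes smooth ones.

\subsection{The problem}

Let $S=\R\times(0,1)$. Fix $d>0$, as small as desired, and a concave function $U$ on $[0,1]$ which is affine on $[0,4d]$ and on $[1-4d,1]$, and satisfies
\begin{equation}\label{eq:U}
 U(0)=U(1)=0,\qquad U'(0)-U'(1)=1,\qquad \sigma:=U'(0)+U'(1)\ne0 .
\end{equation}
The middle condition only fixes the unit of time. The background velocity is $(-U(y),0)$, and the Euler equations for the vorticity $\omega=v_x-u_y$ read
\begin{equation}\label{eq:euler}
\begin{gathered}
 \omega_t+u\omega_x+v\omega_y=0,\qquad (u,v)=(-U+\phi_y,-\phi_x),\\
 -\Delta\phi=\zeta:=\omega-U'\ \text{ in } S,\qquad \phi=0\ \text{ on }\partial S,
\end{gathered}
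\end{equation}
with $\phi$ bounded. Every $\omega_0\in L^\infty(S)$ gives a unique global solution. Its velocity is log-Lipschitz and its vorticity is carried by the flow; see \cite{Yu} and \cite[Section 2]{GL}. We always assume that the vorticity stays within the range of the background,
\begin{equation}\label{eq:range}
 U'(1)\le\omega_0\le U'(0).
\end{equation}

To measure perturbations, we slice the vorticity into layers. For $0<r<1$ let
\[
 \rho_r=\one_{\{\omega>U'(1)+r\}},\qquad h_r=\big|\{y\in(0,1): U'(y)>U'(1)+r\}\big|\in[4d,1-4d].
\]
Then $\omega=U'(1)+\int_0^1\rho_r\,dr$, and the shear flow has $\rho_r=\one_{y<h_r}$. Given heights $H=(H_r(x))_{0<r<1}$, set
\[
 p[H](t,x)=\int_0^1\!\!\int_0^1|y-H_r|\,\big|\rho_r-\one_{y<H_r}\big|\,dy\,dr .
\]
For example, the two-layer flow
\begin{equation}\label{eq:tent}
 U(y)=\min\{(1-h)y,\ h(1-y)\},\qquad h\ne\tfrac12,
\end{equation}
has $h_r\equiv h$. If its perturbed interface happens to be a graph $y=h+\eta(x)$, then $p[h+F]=\frac12(\eta-F)^2$ for any function $F(x)$.

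With $I=\int_0^1U^2\,dy$, the relevant KdV equation and its solitons are
\begin{equation}\label{eq:kdv}
 b_\tau+Ib_{XXX}+\sigma bb_X=0,\qquad Q_c(X)=\frac{3c}{\sigma}\sech^2\Big(\frac12\sqrt{\frac cI}\,X\Big).
\end{equation}
An \emph{$N$-soliton} with speeds $c_1>\dots>c_N>0$ is one of the explicit solutions $f_*$ of \cite{Hi}. It is smooth, it decays exponentially in $X$, and $f_*(\tau)-\sum_jQ_{c_j}(\cdot-c_j\tau-X_j^\pm)\to0$ in $H^1$ as $\tau\to\pm\infty$, for some constants $X_j^\pm$.

\subsection{Main results}

We first describe the solitary waves. The \emph{wall layers} consist of the points within distance $d$ of $\partial S$, and the \emph{core} is the rest of $S$.

\begin{prop}\label{prop:waves}
There is $\beta_0>0$ such that, for each small $s>0$, \eqref{eq:euler} has a solution $\phi=\Phi^s(x-st,y)$ with $\Phi^s\in W^{2,\infty}(S)$ even in $x$. Its layers are $\rho_r=\one_{y<H^s_r(x-st)}$, where $H_r^s(x)=h_r+s\eta_r(s,\sqrt s\,x)$ and $\eta_r$ is $C^1$. Writing $X=\sqrt s\,x$, the following hold as $s\to0$, uniformly in $r$.
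\begin{enumerate}[label=\rm(\alph*)]
\item $|\nabla\Phi^s|\le Cse^{-\beta_0|X|}$ and $|\Phi^s_x|+|\nabla\Phi^s_x|\le Cs^{3/2}e^{-\beta_0|X|}$.
\item $s^{-1}\Phi^s_y-Q_1(X)U'(y)\to0$ uniformly in the wall layers.
\item $|\eta_r-Q_1|+|\partial_X\eta_r-Q_1'|+s|\partial_s\eta_r|\le o(1)e^{-\beta_0|X|}$. Also $|\eta_r-A^s|\le Cse^{-\beta_0|X|}$, for functions $A^s(X)$ which converge to $Q_1$ in $H^1$.
\end{enumerate}
\end{prop}

Our main result determines the upstream behaviour, for all time, of solutions which start near an $N$-soliton.

\begin{thm}\label{thm:main}
Let $f_*$ be an $N$-soliton with speeds $c_1>\dots>c_N>0$, and let $\alpha>0$ and $0<\gamma<c_N$. There exist $\delta_0,\kappa>0$ such that the following holds whenever $0<\eps\le\delta\le\delta_0$. Suppose that $\omega_0$ satisfies \eqref{eq:range} and that, at $t=0$,
\begin{enumerate}[label=\rm(\roman*)]
\item $\int_\R p[h+\eps^2f(\eps\,\cdot)]\,dx\le\delta\eps^5$ for some $f$ with $\|f-f_*(0)\|_{H^1}\le\delta$;
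\item $\int_\R e^{\alpha\eps|x|}p[h]\,dx\le1$;
\item $\omega_0=U'$ within distance $3d$ of the walls.
\end{enumerate}
Then there are speeds $s_j$ and phases $x_j$ such that
\[
 \psi=\phi-\sum_{j=1}^N\Phi^{s_j}(x-s_jt-x_j,y)
\]
satisfies, on $S_t=S\cap\{x>\gamma\eps^2t\}$,
\begin{equation}\label{eq:conv}
 \|\Delta\psi\|_{L^1(S_t)}+\|\nabla\psi\|_{L^1\cap L^\infty(S_t)}\le e^{-\kappa\eps^3t}\qquad\text{for all }t\ge\eps^{-4}.
\end{equation}
As $\delta\to0$ we have $\eps^{-2}s_j\to c_j$, and the fraction of the conserved impulse $\int p[h]\,dx$ carried by the $N$ waves tends to $1$. The same holds as $t\to-\infty$ in $\{x<\gamma\eps^2t\}$, with possibly different speeds and phases.
\end{thm}

Thus $N$ exact solitary waves come in from $t=-\infty$, overtake one another, and leave as $N$ exact solitary waves with nearly the same speeds. Both the velocity and the vorticity converge strongly. For a single wave we also obtain stability in the sense of Lyapunov.

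\begin{thm}\label{thm:single}
Fix $\gamma\in(0,1)$, let $s>0$ be sufficiently small, and put $\eps=\sqrt s$ and $\alpha=\beta_0$. For every $\varrho>0$ there is $\varrho'>0$ with the following property. If $\omega_0$ satisfies \eqref{eq:range}, {\rm(ii)}, {\rm(iii)} and $\int p[H^s]\,dx\le\varrho'$, then
\[
 \sup_{t\in\R}\ \inf_{x_0\in\R}\int_\R p[H^s(\cdot-x_0)]\,dx\le\varrho,
\]
and \eqref{eq:conv} holds with $N=1$ and $|s_1-s|+|x_1|\le\varrho$.
\end{thm}

\begin{rk}
The profile \eqref{eq:tent} is the case of \cite{MSW} in which the lower layer has vorticity $1-h$, that is, regions (ii) and (v) of their Table~1. After reversing the velocity, their waves are exactly the $\Phi^s$; see Remark~\ref{rk:MSW}. These are all of the waves in \cite{MSW} whose critical layer is bounded.
\end{rk}

\begin{rk}
Theorem~\ref{thm:main} applies to $\omega_0=U'(y-\eps^2f(\eps x))$ for every $f\in C_c^\infty$ close to $f_*(0)$ in $H^1$ and all small $\eps$, where $U$ is extended affinely. If $U$ is smooth, these data approach the shear flow in every Sobolev norm as $\eps\to0$. Hence arbitrarily small, smooth, compactly supported perturbations can produce any prescribed number of solitary waves.
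\end{rk}

\begin{rk}
We do not treat the remaining waves of \cite{MSW}. These have an unbounded critical layer, beyond which fluid overtakes the wave from behind. Nor do we treat profiles $f$ far from an $N$-soliton, or describe the wake in $x<\gamma\eps^2t$ beyond the smallness of its impulse. Hypothesis (iii) is used to keep foreign vorticity out of the eddy which each wave carries along one wall.
\end{rk}

\subsection{Related work}

Nonlinear asymptotic stability for the two-dimensional Euler equations was first proved by Bedrossian and Masmoudi \cite{BM}, for Gevrey perturbations of Couette flow. It was extended to monotone shear flows by Ionescu and Jia \cite{IJ} and by Masmoudi and Zhao \cite{MZ}, and to point vortices in \cite{IJ2}. The result closest to ours is that of Guo and Luo \cite{GL}. They show that small, compactly supported, bounded vorticity perturbations of certain shear flows in $S$ leave every compact set. Their hypotheses exclude profiles which vanish at both walls. In all of these works the limit is a shear or radial flow.

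For vortex pairs and their analogues in channels, variational methods give orbital stability \cite{BNL,AC,DL}, but not convergence. We know of no earlier asymptotic stability theorem for a localised travelling wave of the two-dimensional Euler equations, and of no description of a collision of such waves which is valid for all time. For water waves, Pego and Sun \cite{PS} proved linear asymptotic stability. For the Euler--Poisson system there is a conditional nonlinear result \cite{BCM}.

On the steady side, Hamel and Nadirashvili \cite{HN} showed that a flow in a channel whose speed is bounded away from zero is a shear flow, so we cannot avoid dealing with stagnation. Further steady flows in channels are constructed in \cite{DMSW,GLQ,HXZ}. Time-dependent vorticity fronts without walls are studied over long finite times in \cite{HMSZ}. Formal derivations of KdV equations on shear flows go back at least to Benney \cite{Be}, and the uniformly displaced profile $U(y-F(x))$ is familiar from Smith's theory of channel flow \cite{Sm}.

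Several of our tools are borrowed. The impulse was used as a Lyapunov functional by Marchioro and Pulvirenti \cite{MP}. Weighted $L^2$ identities for KdV are due to Kato \cite{Ka}, and their use in stability to Martel and Merle \cite{MM}. Section~\ref{sec:orbital} follows the scheme of Martel, Merle and Tsai \cite{MMT}. We use the linear decay theorem of Pego and Weinstein \cite{PW}. The idea of transferring it to a system with a KdV limit comes from the work of Friesecke and Pego \cite{FP} on lattices, which Mizumachi \cite{Mi} extended to $N$ waves. What is new here is a way to carry out such a programme for a transported vorticity with no regularity, and in the presence of eddies.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects elliptic estimates and conserved quantities. In Section~\ref{sec:reform} we define an amplitude $b$ directly from the stream function. We show that it solves the KdV equation up to errors controlled by the energy, and that $p[H]$ obeys an inequality of Kato type. Both facts rest on an elementary inequality on vertical sections, Lemma~\ref{lem:column}. In Section~\ref{sec:stab} we prove orbital stability, and then exponential decay for as long as no foreign vorticity lies in the wall layers upstream. In Section~\ref{sec:paths} we use this decay to show that none ever arrives, and deduce the two theorems. Proposition~\ref{prop:waves} is proved in the appendix.

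\section{Preliminaries}\label{sec:prelim}

Until the end of the proof of Theorem~\ref{thm:main} we assume its hypotheses and take $t\ge0$. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. The positive constants $C,K$ (large) and $\kappa$ (small) depend only on $U,d,f_*,\alpha,\gamma$ and may change from line to line. By $o(1)$ we mean a quantity which tends to zero with $\delta$, uniformly in $\eps\le\delta$, in the solution and in time. We decrease $\delta_0$ whenever needed.

We write $\iint$ for $\int_0^1\int_0^1dy\,dr$. Extend $U$ affinely to $\R$, and put $\Psi_0(y)=\int_0^yU$ and $\nu=-U''$. The probability measure $\nu$ is the image of $dr$ under $r\mapsto h_r$. Fix a smooth function $0\le\chi(y)\le1$ which equals $1$ near the walls and $0$ in the core.

Let $\bar h_r=\int_0^1\rho_r\,dy$. Since $\rho_r-\one_{y<H_r}$ has the sign of $y-H_r$, direct integration gives
\begin{equation}\label{eq:pyth}
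 p[H]=p[\bar h]+\tfrac12\int_0^1(\bar h_r-H_r)^2\,dr .
\end{equation}
This identity and the bound $|\rho_r-\one_{y<H_r}|\le1$ imply, respectively,
\begin{equation}\label{eq:triangle}
 p[H]^{1/2}\le p[\hat H]^{1/2}+\|H-\hat H\|_{L^2(dr)},\qquad \iint|\rho_r-\one_{y<H_r}|\le2p[H]^{1/2}.
\end{equation}

A \emph{reference flow} $(\Phi,H)$ is either the shear flow $(0,h)$ or a translate of a travelling wave from Proposition~\ref{prop:waves}. Given one, we write
\[
 \xi_r=\rho_r-\one_{y<H_r},\qquad\psi=\phi-\Phi,\qquad\text{so that}\qquad-\Delta\psi=\int_0^1\xi_r\,dr .
\]
For the shear flow we write $\zeta_r$ in place of $\xi_r$. The Dirichlet Green function of $S$ satisfies
\begin{equation}\label{eq:green}
 |\nabla G(\mathbf z,\mathbf z')|\le C|\mathbf z-\mathbf z'|^{-1}e^{-|x-x'|}.
\end{equation}

\begin{lem}\label{lem:elliptic}
If $w(x)>0$ and $|w'|\le w$, then $\int_Sw|\nabla\psi|^2\le C\int_\R w\,p[H]\,dx$. Each first derivative of $\psi$ satisfies $|\partial\psi(\mathbf z)|\le C\|\partial\psi\|_{L^2(S\cap B_1(\mathbf z))}^{12/25}$.
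\end{lem}
\begin{proof}
By monotone approximation we may assume that $w$ is integrable. Then
\[
 \int_Sw|\nabla\psi|^2=\int_\R w\iint\psi\xi_r\,dx-\int_Sw'\psi\psi_x .
\]
By \eqref{eq:triangle}, $|\iint\psi\xi_r|\le2\|\psi_y\|_{L^2(0,1)}p[H]^{1/2}$. By Poincar\'e's inequality the last term is at most $\frac1{2\pi}\int_S w|\nabla\psi|^2$. This gives the first claim. Since $|\Delta\psi|\le1$, the gradient of $\psi$ is bounded in $C^{12/13}(\overline S)$, and interpolation gives the second.
\end{proof}

Let $\mathcal D=\partial_t+u\partial_x+v\partial_y$. If $k$ is Lipschitz and has the sign of $y-H_r$, then $k\xi_r=k\rho_r+\max(-k,0)$. As $\mathcal D\rho_r=0$, we have in the sense of distributions
\begin{equation}\label{eq:transport}
 \mathcal D(k\xi_r)=\xi_r\,\mathcal Dk .
\end{equation}

\begin{lem}[Conserved quantities]\label{lem:conserved}
The integral $\int e^{\alpha\eps|x|}p[h]\,dx$ is locally bounded in time. The impulse and the energy,
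\[
 P=\int_\R p[h]\,dx,\qquad E=\int_\R\iint\big(\Psi_0(y)-\Psi_0(h_r)\big)\zeta_r\,dx-\frac12\int_S|\nabla\phi|^2,
\]
are independent of time.
\end{lem}
\begin{proof}
Taking $k=y-h_r$ in \eqref{eq:transport} and using $v\zeta=\phi_x\Delta\phi$, we find
\[
 \partial_tp[h]+\partial_x\Big(\iint u(y-h_r)\zeta_r+\frac12\int_0^1(\phi_y^2-\phi_x^2)\,dy\Big)=0 .
\]
Test this against $\min(e^{\alpha\eps|x|},Re^{-|x|})$, apply Lemma~\ref{lem:elliptic} and Gr\"onwall's inequality, and let $R\to\infty$. This proves the first claim, and conservation of $P$ follows. It also follows that $\zeta$ and $\nabla\phi$ lie in $L^1\cap L^\infty$.

By \eqref{eq:transport}, the first term of $E$ has derivative $-\int_SU\phi_x\zeta$. Since $\zeta_t=-\partial_x(u\omega+UU')-\partial_y(v\omega)\in H^{-1}(S)$, we also have $\frac{d}{dt}\frac12\int_S|\nabla\phi|^2=\langle\zeta_t,\phi\rangle=-\int_SU\phi_x\zeta$.
\end{proof}

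\section{Reformulation}\label{sec:reform}

\subsection{The amplitude and the defect}

In this subsection $t$ and $x$ are fixed. We take arbitrary measurable $0\le\rho_r(y)\le1$, heights $H_r$ close to $h_r$, and a small Lipschitz function $\psi(y)$ with $\psi(0)=\psi(1)=0$. With $\xi_r=\rho_r-\one_{y<H_r}$ and $p=p[H]$, define
\[
 A=\iint\xi_r,\qquad B=\frac1I\int_0^1\psi U\,dy,\qquad\psi^\perp=\psi-BU,\qquad D=p[H+B]+\int_0^1(\psi^\perp_y)^2\,dy .
\]
We call $B$ the \emph{amplitude} and $D$ the \emph{defect}. The defect measures how far the section is from a uniform displacement by $B$. By \eqref{eq:pyth}, $p[H+B]=p-AB+\frac12B^2\ge\frac12(A-B)^2$. Hence
\begin{equation}\label{eq:ABD}
 A^2\le2p,\qquad(A-B)^2\le2D,\qquad p\le B^2+2D,\qquad B^2\le4p+4D .
\end{equation}
Where $|y-H_r|>2|B|$ we have $\xi_r=\rho_r-\one_{y<H_r+B}$ and $|y-H_r|\le2|y-H_r-B|$. Therefore
\begin{equation}\label{eq:tail}
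 \iint\one_{|y-H_r|>2|B|}\,(y-H_r)\xi_r\le2D .
\end{equation}

The operator $L=-\partial_y^2-\nu/U$ is non-negative on $H_0^1(0,1)$, since its quadratic form is $\int U^2((\psi/U)_y)^2\,dy$. Its kernel is spanned by $U$. By compactness there is $\theta_0<1$ such that
\begin{equation}\label{eq:gap}
 \int\frac{(\psi^\perp)^2}{U}\,d\nu\le\theta_0^2\int_0^1(\psi_y^\perp)^2\,dy .
\end{equation}

\begin{lem}\label{lem:column}
Given $C_0,\kappa_0>0$, there exist $\lambda_0,\kappa,C>0$ with the following property. Suppose that $|H_r-h_r|\le\lambda\le\lambda_0$, that $|\psi_y|\le\lambda_0$, and that
\[
 W_r(y)\ge\max\big\{\kappa_0,\ U(h_r)-C_0(\lambda+|y-H_r|)\big\}\qquad\text{wherever }\xi_r(y)\ne0 .
\]
Then
\begin{equation}\label{eq:column}
 \iint(W_r-|\psi_y|)(y-H_r)\xi_r-\iint\psi\xi_r+\frac12\int_0^1\psi_y^2\,dy\ \ge\ \kappa D-C(\lambda+|B|)B^2 .
\end{equation}
\end{lem}
\begin{proof}
Let $q_r=\int\xi_r\,dy$, $p_r=\int(y-H_r)\xi_r\,dy$ and $D_r=p_r-Bq_r+\frac12B^2$. Then $D_r\ge\frac12(q_r-B)^2$ and $\int D_r\,dr=p[H+B]$. The principal part of the left side of \eqref{eq:column} is
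\begin{align*}
 \mathcal Q&=\int_0^1\big(U(h_r)p_r-\psi(h_r)q_r\big)\,dr+\frac12\int_0^1\psi_y^2\,dy\\
 &=\int_0^1\big(U(h_r)D_r-\psi^\perp(h_r)(q_r-B)\big)\,dr+\frac12\int_0^1(\psi^\perp_y)^2\,dy .
\end{align*}
Here we used $\int U'\varphi'\,dy=\int\varphi(h_r)\,dr$ for $\varphi\in H_0^1$. By \eqref{eq:gap} and Cauchy--Schwarz, the cross term is at most $\theta_0$ times the sum of the other two. So $\mathcal Q\ge2\kappa_1D$ for some $\kappa_1>0$.

Suppose first that $\xi_r$ vanishes for $|y-H_r|>\varrho$, where $\varrho$ is to be chosen. By \eqref{eq:tail},
\[
 M:=\iint(y-H_r)^2|\xi_r|\le2\varrho D+C|B|^3 .
\]
Writing $\psi=BU+\psi^\perp$, and using Cauchy--Schwarz and Hardy's inequality, we obtain
\begin{align*}
 \iint\big(|\psi_y||y-H_r|+|\psi(y)-\psi(H_r)|\big)|\xi_r|&\le C|B|p+3D^{1/2}M^{1/2},\\
 \int_0^1|\psi(H_r)-\psi(h_r)||q_r|\,dr&\le C\big(\lambda|B|+\lambda^{1/2}D^{1/2}\big)p^{1/2}.
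\end{align*}
Replacing $W_r$ by $U(h_r)$ costs at most $C_0(\lambda p+M)$. Now $|B|\le C\lambda_0$ and $p\le B^2+2D$. By Young's inequality, the three errors sum to at most $\kappa_1D+C(\lambda+|B|)B^2$ if $\varrho$ and $\lambda_0$ are small. This proves \eqref{eq:column} in this case, and fixes $\varrho$.

In general, let $p^\sharp$ be the contribution of $\{|y-H_r|>\varrho\}$ to $p$. That part of $\xi_r$ adds at least $(\kappa_0-\lambda_0-\lambda_0/\varrho)p^\sharp$ to the left side of \eqref{eq:column}, and at most $(1+|B|/\varrho)p^\sharp$ to $D$. Decreasing $\lambda_0$ and $\kappa$ completes the proof.
\end{proof}

\subsection{Bounds from the energy}

We now apply these definitions at every $(t,x)$, and rescale by
\begin{gather*}
 X=\eps x,\qquad\tau=\eps^3t,\qquad a=\eps^{-2}A,\qquad b=\eps^{-2}B,\qquad\fp=\eps^{-4}p[H],\\
 \fn=\fp+\eps^{-4}\int_0^1|\nabla\psi|^2\,dy,\qquad\fd=\eps^{-6}\Big(D+\int_0^1\psi_x^2\,dy\Big).
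\end{gather*}
We define $\fd^\circ$ like $\fd$, with the same $\psi$ but with $\xi_r$ set to zero in the wall layers. By \eqref{eq:ABD},
\begin{equation}\label{eq:scaled}
\begin{gathered}
 a^2\le2\fp,\qquad(a-b)^2\le2\eps^2\fd,\qquad Ib_X^2\le\fd,\qquad\fp\le b^2+2\eps^2\fd,\\
 \fn\le C(\fp+\eps^2\fd^\circ),\qquad\fd^\circ\le C\eps^{-2}\fn .
\end{gathered}
\end{equation}
From now on, these letters and $A,B,D$ refer to the shear flow, and carry a tilde when they refer to a general reference flow. Let $E_0(f)=\int(\frac I2f_X^2-\frac\sigma6f^3)\,dX$ be the KdV energy.

\begin{prop}\label{prop:energy}
At all times,
\begin{gather}
 \|b\|_{H^1}+\int(\fn+\fd)\,dX\le C,\qquad\int|\fp-\tfrac12b^2|\,dX\le C\eps,\label{eq:apriori}\\
 \|b\|_{L^2}=\|f_*(0)\|_{L^2}+o(1),\qquad E_0(b)\le E_0(f_*(0))+o(1).\label{eq:PE}
\end{gather}
Moreover $\|\nabla\phi\|_{L^\infty}=o(1)$, $\|v\|_{L^\infty}\le C\eps^{6/5}$, and
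\begin{equation}\label{eq:wall}
 |\nabla\phi|\le C\eps^2\big(|b(\tau,X)|+\eps^{1/2}\big)\qquad\text{in the wall layers.}
\end{equation}
\end{prop}
\begin{proof}
By (i) and \eqref{eq:pyth}, $\eps^{-3}P=\frac12\|f\|_{L^2}^2+O(\eps)$. Lemma~\ref{lem:elliptic} then gives $\|\nabla\phi\|_{L^2}^2\le C\eps^3$ and $\|\nabla\phi\|_{L^\infty}=o(1)$. For a function $\varphi$ on a vertical section, put
\[
 \mathsf E(\varphi)=\iint\big(\Psi_0(y)-\Psi_0(h_r)-\varphi\big)\zeta_r+\frac12\int_0^1\varphi_y^2\,dy .
\]
Then $E$ is the minimum of $\int\mathsf E(\varphi)\,dx+\frac12\int_S\varphi_x^2$ over $H_0^1(S)$, and it is attained at $\varphi=\phi$.

For a small number $F$, let
\[
 \varphi^F(y)=\Psi_0(y)-\Psi_0(y-F)+\tfrac12F^2(U'(0)-y).
\]
This vanishes at $y=0,1$ and satisfies $-\varphi^F_{yy}=U'(y-F)-U'(y)$ and $\partial_F\varphi^F=U+O(F)$. Put $\xi_r=\rho_r-\one_{y<h_r+F}$ and $\psi=\varphi-\varphi^F$. Expanding, we find
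\begin{equation}\label{eq:expand}
\begin{aligned}
 \mathsf E(\varphi)={}&e(F)-\tfrac12F^2\iint(U'(0)-y)\xi_r\\
 &+\iint\big(\Psi_0(y-F)-\Psi_0(h_r)\big)\xi_r-\iint\psi\xi_r+\frac12\int_0^1\psi_y^2\,dy,
\end{aligned}
\end{equation}
where $e(F)$ is the value for $\xi_r=\psi=0$. Since $\varphi^F$ minimises $\mathsf E$ when $\xi_r=0$, and $\int h_r\,dr=-U'(1)$, we have $e'(F)=-\frac12F^2\int(U'(0)-h_r-F)\,dr=-\frac12F^2(\sigma-F)$. Thus $e(F)=-\frac\sigma6F^3+\frac18F^4$.

At $t=0$, take $F=\eps^2f(\eps x)$ and the test function $\varphi=\varphi^F$. Then $\mathsf E\le e(F)+Cp[h+F]+CF^2p[h+F]^{1/2}$, so (i) gives
\begin{equation}\label{eq:Eupper}
 E\le\eps^5\big(E_0(f_*(0))+o(1)\big).
\end{equation}

For lower bounds we take $\varphi=\phi$. Lemma~\ref{lem:column} applies to the second line of \eqref{eq:expand}, with $W_r(y)$ the mean of $U$ between $h_r$ and $y-F$. The choice $F=0$ gives $\mathsf E\ge\kappa D-C|B|^3$. We have $\|B\|_{L^2}^2\le C\eps^3$, $I\|B_x\|_{L^2}^2\le\int_S\phi_x^2$ and $\int|B|^3\le C\|B\|_{L^2}^{5/2}\|B_x\|_{L^2}^{1/2}$. So \eqref{eq:Eupper} yields
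\[
 \int_\R D\,dx+\int_S\phi_x^2\le C\eps^5 .
\]
Since $p[h]-\frac12B^2=p[h+B]+B(A-B)$, this proves \eqref{eq:apriori} and the first part of \eqref{eq:PE}. With Lemma~\ref{lem:elliptic} it also gives $|v|\le C\eps^{6/5}$.

Next choose $F=B$. The amplitude of $\psi$ is now $O(B^2)$. If $D'$ is the corresponding defect, then the second line of \eqref{eq:expand} is at least $\kappa D'-C|B|^5$, while $\iint|\xi_r|\le C(D'^{1/2}+B^2)$. Hence $\mathsf E\ge-\frac\sigma6B^3-CB^4$. With \eqref{eq:Eupper}, this gives the second part of \eqref{eq:PE}.

Finally, let $\Omega=(x-1,x+1)\times(0,2d)$. By \eqref{eq:tail}, $\|\zeta\|_{L^1(\Omega)}\le C\eps^5$. Since $|\zeta|\le1$, \eqref{eq:green} shows that the Green potential of $\zeta\one_\Omega$ is $O(\eps^{5/2})$ in $C^1$. The rest of $\phi$ is harmonic in $\Omega$ and vanishes on $y=0$. Therefore, for $y\le d$,
\[
 |\nabla\phi(x,y)|\le C\|\phi\|_{L^2(\Omega)}+C\eps^{5/2}\le C\sup_{|x'-x|\le1}|B(x')|+C\eps^{5/2}.
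\]
As $b$ is bounded in $C^{1/2}$, this gives \eqref{eq:wall}. The upper wall is the same.
\end{proof}

\subsection{The evolution equations}

The solitary reference flows we need have speed $s=\eps^2c$ with $c\in[\frac12c_N,2c_1]$, and are centred at $X=Z(\tau)$, where $Z'=c$. Their heights are $H_r=h_r+\eps^2\Theta_r(c,X-Z)$, where $\Theta_r(c,Y)=c\,\eta_r(\eps^2c,\sqrt c\,Y)$. By Proposition~\ref{prop:waves}(c), for a small fixed $\beta>0$,
\begin{equation}\label{eq:Theta}
 |\Theta_r-Q_c|+|\partial_Y(\Theta_r-Q_c)|+|\partial_c(\Theta_r-Q_c)|\le o(1)e^{-\beta|Y|},
\end{equation}
and $Q_c$, $Q_c'$, $\partial_cQ_c$ are $O(e^{-\beta|Y|})$. We put $g=e^{-\beta|X-Z|}$ for such a wave, and $g=0$ for the shear flow. By \eqref{eq:triangle}, $\int\tilde\fp\,dX\le C$. Lemma~\ref{lem:elliptic} with $w=e^{-\dist(X,J)}$ therefore gives, for any interval $J$ and any $R>0$,
\begin{equation}\label{eq:local}
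 \int_J\tilde\fn\,dX\le C\int_{J+[-R,R]}\tilde\fp\,dX+Ce^{-R}.
\end{equation}
We call $(\tau,X)$ \emph{clean} if $\zeta$ vanishes in the wall layers of that vertical section. At such points $\tilde\fd^\circ=\tilde\fd$.

\begin{lem}[The amplitude equation]\label{lem:kdv}
We have
\begin{equation}\label{eq:amp}
 a_\tau+Ib_{XXX}+\sigma bb_X=\partial_XR_1+\partial_X^2R_2,\qquad\|R_1\|_{L^1}+\|R_2\|_{L^1}\le C\eps .
\end{equation}
For a solitary reference flow, on any open set of clean points,
\begin{equation}\label{eq:linamp}
\begin{gathered}
 \tilde a_\tau+I\tilde b_{XXX}+\sigma\partial_X\big(Q_c(X-Z)\tilde b\big)=\partial_X\tilde R_1+\partial_X^2\tilde R_2,\\
 |\tilde R_1|+|\tilde R_2|\le o(1)(\tilde\fn+\tilde\fd)^{1/2}+C\tilde\fn .
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
Integrating \eqref{eq:euler} in $y$ gives $A_t+\partial_x\int u\omega\,dy=0$. Since $U$ vanishes at both walls, $\int UU'\,dy=0$ and $-\int U\zeta\,dy=IB_{xx}-\int U'\phi_y\,dy$. Hence $\int u\omega\,dy=IB_{xx}+\int\phi_y\zeta\,dy$. We split the last integral using $\chi$, and apply
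\begin{equation}\label{eq:stress}
 \phi_y\Delta\phi=\partial_x(\phi_x\phi_y)+\tfrac12\partial_y(\phi_y^2-\phi_x^2)
\end{equation}
to the part containing $1-\chi$. The result is the exact identity
\begin{equation}\label{eq:exact}
 A_t+IB_{xxx}+\partial_x\int_0^1\Big(\tfrac12\chi'(\phi_x^2-\phi_y^2)+\chi\phi_y\zeta\Big)dy=\partial_x^2\int_0^1(1-\chi)\phi_x\phi_y\,dy .
\end{equation}
Now $\phi_y=BU'+\phi_y^\perp$ and $-\int\chi'U'^2\,dy=U'(0)^2-U'(1)^2=\sigma$. Also $\int\chi|\zeta|\,dy\le CD$ by \eqref{eq:tail}. After rescaling we obtain \eqref{eq:amp}, with $|R_1|\le C(\eps|b|\fd^{1/2}+\eps^2\fd)$ and $|R_2|\le C\eps\fn$.

For \eqref{eq:linamp}, subtract from \eqref{eq:exact} the same identity for the reference flow. The term $\chi\zeta$ vanishes for both flows. The terms quadratic in $\psi$ contribute $O(\tilde\fn)$. By Proposition~\ref{prop:waves}(b),
\[
 -\eps^{-4}\int_0^1\chi'\Phi_y\psi_y\,dy=\sigma Q_c\tilde b+o(1)\tilde\fn^{1/2}+O(\eps\tilde\fd^{1/2}).
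\]
By Proposition~\ref{prop:waves}(a), the other linear terms contribute $O(\eps\tilde\fn^{1/2})$.
\end{proof}

The next lemma does not require clean points.

\begin{lem}[Transport of impulse]\label{lem:kato}
There is $\alpha_0>0$ such that the following holds for every reference flow as above, and every weight $w(\tau,X)\ge0$ for which $w,w_\tau,w_X,w_{XX},w_{XXX}$ are $O(e^{\alpha|X|})$ locally in time. We have $\frac d{d\tau}\int w\tilde\fp\,dX=\int\mathfrak j\,dX$, where
\begin{equation}\label{eq:crude}
 |\mathfrak j|\le C\eps^{-2}\big(w+|w_\tau|+|w_X|+|w_{XXX}|\big)\tilde\fn .
\end{equation}
At points where $|w_{XXX}|\le\alpha_0^2w_X$ and $w_\tau=-Vw_X$ with $V\ge\gamma/2$, we also have
\begin{equation}\label{eq:kato}
 \mathfrak j\le-w_X\big(\tfrac12V\tilde\fp+\kappa\tilde\fd^\circ\big)+Cm\,w_X\tilde\fp+Cg\,w\tilde\fn,\qquad m:=|b|+g+\eps^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
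Let $\Psi=\Psi_0+sy-\Phi$, with $s=0$ for the shear flow, and put $\Gamma=-(1-\chi)\Psi_x/\Psi_y$. The curve $y=H_r$ is a level line of $\Psi$, so $\partial_xH_r=\Gamma(x,H_r)$. By Proposition~\ref{prop:waves}(a), $|\Gamma|+|\nabla\Gamma|\le C\eps^3g$. We have
\[
 \mathcal D(y-H_r)=(\Psi_x+\Psi_y\partial_xH_r)-\psi_x-\psi_y\partial_xH_r=-\psi_x-\Gamma\psi_y+O(\eps^3g|y-H_r|),
\]
because the bracket vanishes at $y=H_r$ and its $y$-derivative is $O(\eps^3g)$. Insert this into \eqref{eq:transport}, integrate in $y$ and $r$, and use \eqref{eq:stress} for $\psi$. This gives
\[
 \partial_tp[H]=\partial_x\Big(-\iint u(y-H_r)\xi_r+\int_0^1\big(\tfrac12\psi_x^2-\tfrac12\psi_y^2+\Gamma\psi_x\psi_y\big)dy\Big)+O(\eps^7g\tilde\fn).
\]
Inside the bracket we add the identity
\[
 0=-\iint\psi\xi_r+\int_0^1|\nabla\psi|^2\,dy-\tfrac12\partial_x^2\int_0^1\psi^2\,dy .
\]
After rescaling we find $\tilde\fp_\tau=\partial_X\mathfrak f-\partial_X^3\mathfrak g+O(g\tilde\fn)$, where $\mathfrak g=\frac12\eps^{-4}\int\psi^2\,dy\le\tilde\fn$ and
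\[
 \eps^6\mathfrak f=\iint(U-\Phi_y-\psi_y)(y-H_r)\xi_r-\iint\psi\xi_r+\int_0^1\big(\tfrac12\psi_y^2+\tfrac32\psi_x^2+\Gamma\psi_x\psi_y\big)dy .
\]
Thus $\mathfrak j=w_\tau\tilde\fp-w_X\mathfrak f+w_{XXX}\mathfrak g+O(gw\tilde\fn)$, and \eqref{eq:crude} follows.

To bound $\mathfrak f$ from below, apply Lemma~\ref{lem:column} to the part of $\xi_r$ in the core, with $W_r=U-\Phi_y$ and $\lambda=C\eps^2g$. Since $|\tilde b|\le Cm$, the error term in that lemma is $O(\eps^6m\tilde\fn)$, and so is the term containing $\Gamma$. In the wall layers we have $U\ge0$ and $|y-H_r|\ge d$, and \eqref{eq:wall} gives $|\phi_y|+|\psi|\le C\eps^2m$. The rest of $\xi_r$ therefore contributes at least $-C\eps^6m\tilde\fp$. Using $\tilde\fn\le C(\tilde\fp+\eps^2\tilde\fd^\circ)$ and $m\le C$, we conclude that
\[
 \mathfrak f\ge\kappa\tilde\fd^\circ-Cm\tilde\fp .
\]
The same bound on $\tilde\fn$ lets us absorb $w_{XXX}\mathfrak g$ when $\alpha_0$ is small. This proves \eqref{eq:kato}.
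\end{proof}

\section{Stability of the wave train}\label{sec:stab}

From now on we put $\ell=\eps^{-1/10}$.

\subsection{Orbital stability}\label{sec:orbital}

\begin{prop}\label{prop:orbital}
There exist $T\le\ell$ and Lipschitz functions $Z_1,\dots,Z_N$ on $[0,\infty)$, with $|Z_j(0)|\le C$ and $Z_j'=c_j+o(1)$, such that in $L^2\cap L^\infty$
\[
 b(\tau)=f_*(\tau)+o(1)\quad\text{for }\tau\le T,\qquad b(\tau)=\sum_jQ_{c_j}(\cdot-Z_j(\tau))+o(1)\quad\text{for }\tau\ge T .
\]
\end{prop}
\begin{proof}
\emph{Step 1: bounded times.} Take a sequence of solutions with $\delta\to0$. By \eqref{eq:apriori} and \eqref{eq:amp}, $b$ is bounded in $L^\infty H^1$, $a-b\to0$ in $L^\infty L^2$, and $a_\tau$ is bounded in $L^\infty H^{-3}$. A subsequence of $b$ therefore converges in $L^2_{\rm loc}$, locally uniformly in time, to a weak solution $b_\infty\in L^\infty H^1$ of \eqref{eq:kdv}. By (i), $b_\infty(0)=f_*(0)$.

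The difference $q=b_\infty-f_*$ satisfies $q_\tau+Iq_{XXX}=-\sigma\partial_X(\frac12q^2+f_*q)\in L^\infty L^2$. Hence $\frac d{d\tau}\|q\|_{L^2}^2=-\sigma\int q^2\partial_Xf_*$, and so $q=0$. By \eqref{eq:PE} the convergence holds in $L^2(\R)$, and by interpolation in $L^\infty$. We may therefore choose $T=T(\delta)\le\delta^{-1/10}$ tending to infinity so slowly that the first assertion holds.

\emph{Step 2: modulation.} Write $\mathsf Q_j=Q_{c_j}(\cdot-Z_j)$ and $\mathsf Q=\sum_j\mathsf Q_j$, and fix a small $\varrho>0$. The implicit function theorem defines $Z_j(\tau)$ for $\tau\ge T$ by
\begin{equation}\label{eq:orth}
 \langle a-\mathsf Q,\partial_X\mathsf Q_j\rangle=0,\qquad Z_j(T)=c_jT+X_j^++o(1),
\end{equation}
for as long as $\|b-\mathsf Q\|_{L^\infty}\le\varrho$ and the $Z_j$ remain far apart. Differentiating \eqref{eq:orth} and using \eqref{eq:amp} gives
\[
 Z_j'=c_j+O(\|b-\mathsf Q\|_{L^\infty})+o(1).
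\]
Thus $Z_j-Z_{j+1}\ge\kappa\tau$, and only the first condition can fail. Let $\mathcal I$ be the maximal interval starting at $T$ on which it holds. The map $\tau\mapsto b(\tau)\in L^\infty$ is continuous, since \eqref{eq:green} shows that $\phi_t$ is bounded. It is therefore enough to prove that $\|b-\mathsf Q\|_{L^2}=o(1)$ on $\mathcal I$. For then $\mathcal I=[T,\infty)$, and we can extend $Z_j$ to $[0,T]$ with slope $c_j$.

\emph{Step 3: monotonicity.} For $j<N$, apply \eqref{eq:kato} with the shear flow as reference and
\[
 w_j=\Big(1+\exp\big(-\alpha_0(X-\tfrac12Z_j-\tfrac12Z_{j+1})\big)\Big)^{-1}.
\]
On $\mathcal I$ we have $m\le2\varrho+|\mathsf Q|$ and $|\mathsf Q|\partial_Xw_j\le Ce^{-\kappa\tau}$. So $\frac d{d\tau}\int w_j\fp\le Ce^{-\kappa\tau}$ if $\varrho$ is small. With $M_i^0=\frac12\|Q_{c_i}\|_{L^2}^2$, it follows from \eqref{eq:apriori} that
\begin{equation}\label{eq:partial}
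 \frac12\int w_jb^2\,dX\le M_1^0+\dots+M_j^0+o(1)\qquad\text{on }\mathcal I .
\end{equation}

\emph{Step 4: the energy.} By Sz.-Nagy's inequality \cite{Na}, the minimum of $E_0$ subject to $\frac12\|f\|^2_{L^2}=M$ is $\mathcal E(M)=-C_*M^{5/3}$, for some $C_*>0$. The minimisers are the translates of the $Q_c$ with this norm.

Take any sequence with $\delta\to0$, and any times in $\mathcal I$. Along a subsequence, $b(\cdot+Z_j)\rightharpoonup b_j$ in $H^1$. Put $M_j=\frac12\|b_j\|_{L^2}^2$, $M_{N+1}=\lim\frac12\|b-\sum_jb_j(\cdot-Z_j)\|_{L^2}^2$ and $M^0_{N+1}=0$. As the $Z_j$ separate, the $L^2$ norm and $E_0$ split in the limit into the contributions of these $N+1$ pieces. By \eqref{eq:partial} and \eqref{eq:PE},
\begin{gather*}
 \Sigma_j:=\sum_{i\le j}(M_i^0-M_i)\ge0\quad\text{for }j\le N+1,\\
 \sum_{j\le N+1}\mathcal E(M_j)\le\sum_{j\le N}E_0(b_j)+\mathcal E(M_{N+1})\le\sum_{j\le N+1}\mathcal E(M_j^0).
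\end{gather*}
From $\|b_j-Q_{c_j}\|_{L^\infty}\le\varrho$ we get $M_j\ge M_j^0-C\varrho$, and then $\Sigma_j\ge0$ gives $|M_j-M_j^0|\le C\varrho$. So the numbers $k_j=-\mathcal E'(M_j)\ge0$ decrease with $j$. Put $k_{N+2}=0$. Concavity and summation by parts give
\[
 \sum_j\big(\mathcal E(M_j)-\mathcal E(M_j^0)\big)\ge\sum_jk_j(M_j^0-M_j)=\sum_j(k_j-k_{j+1})\Sigma_j\ge0 .
\]
Equality must hold throughout. By strict concavity $M_j=M_j^0$ for all $j\le N+1$, and each $b_j$ is a minimiser. Thus $b_j$ is a small translate of $Q_{c_j}$, and \eqref{eq:orth} forces $b_j=Q_{c_j}$. Since $M_{N+1}=0$, we have $\|b-\mathsf Q\|_{L^2}\to0$.
\end{proof}

With $g_j=e^{-\beta|X-Z_j|}$, we record that
\begin{equation}\label{eq:bsmall}
 |b|\le o(1)+C\sum_jg_j\quad\text{for }\tau\ge\ell,\qquad b(\tau,\gamma\tau-\ell)=o(1)\quad\text{for }\tau\ge0 .
\end{equation}

\subsection{Decay near one wave}

We use the following result of Pego and Weinstein \cite[Section 3 and Theorem 4.2]{PW}, rescaled to fit \eqref{eq:kdv}. Let $L^2_\mu$ be the space with norm $\|e^{\mu Y}q\|_{L^2}$.

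\begin{thm}[Linear decay]\label{thm:PW}
Let $0<\mu<\sqrt{c/(3I)}$. The equation
\begin{equation}\label{eq:lin}
 q_\tau+\partial_Y(Iq_{YY}-cq+\sigma Q_cq)=0
\end{equation}
generates a strongly continuous semigroup on $L^2_\mu$. There are $C,\kappa>0$ such that every solution has the form
\[
 q=k_0Q_c'+k_1(\partial_cQ_c-\tau Q_c')+q^\flat,\qquad|k_0|+|k_1|+e^{\kappa\tau}\|q^\flat(\tau)\|_{L^2_\mu}\le C\|q(0)\|_{L^2_\mu},
\]
with constants $k_0,k_1$.
\end{thm}

Let $\mathcal R=\{(\tau,X):X\ge\gamma\tau-\ell\}$, and let $\tau^*$ be the supremum of the times up to which all points of $\mathcal R$ are clean. We call a function of $\tau$ \emph{negligible} if it is bounded by $e^{-\kappa\tau}$ for $K\ell\le\tau<\tau^*$, for some $\kappa,K$ independent of $\delta$. Multiplication by fixed powers of $\eps^{-1}$ or $\tau$ preserves this property. We call a speed $\lambda$ \emph{quiet} if $\int_{|X-\lambda\tau|\le\kappa\tau}\fp\,dX$ is negligible for some $\kappa>0$.

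Fix a smooth function $0\le\vartheta\le1$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and set $c_0=\infty$.

\begin{lem}\label{lem:decay}
Let $1\le j\le N$, and suppose that $\lambda\in(c_j,c_{j-1})$ is quiet. Put
\[
 w=e^{2\mu(X-Z_j)}\vartheta(X-\lambda\tau),\qquad\cN(\tau)=\min\Big(\int w\tilde\fp\,dX\Big)^{1/2},
\]
where the minimum is over solitary reference flows with $|c-c_j|\le c_j/2$ and $|Z(\tau)-Z_j(\tau)|\le1$. For a small $\mu>0$, independent of $\delta$, the function $\cN$ is negligible. For $K\ell\le\tau<\tau^*$, minimisers satisfy $c=c_j+o(1)$ and $Z=Z_j+o(1)$. If a minimiser is kept as the reference flow for one further unit of time, then $\int w\tilde\fp\,dX$ remains negligible.
\end{lem}
\begin{proof}
All times below lie in $[K\ell,\tau^*)$.

\emph{Step 1: a differential inequality.} We claim that, for the shear flow and for solitary reference flows with $|Z-Z_j|\le2$,
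\begin{equation}\label{eq:diff}
 \frac d{d\tau}\int w\tilde\fp\,dX+\kappa\int w(\tilde\fp+\tilde\fd^\circ)\,dX\le C\int wg_j\tilde\fp\,dX+e^{-3\kappa_1\tau}
\end{equation}
with some $\kappa_1>0$. On $X<\lambda\tau$ we use \eqref{eq:kato}, \eqref{eq:scaled} and \eqref{eq:bsmall}. The only terms not accounted for are $\int wg_i\tilde\fp$ with $i\ne j$. If $2\mu\le\beta$, then
\[
 wg_i\le e^{-2\mu(Z_j-Z_i)}\quad(i>j),\qquad wg_i\le Ce^{2\mu(\lambda\tau-Z_j)-\beta(Z_i-\lambda\tau)}\quad(i<j).
\]
On $[\lambda\tau,\lambda\tau+1]$ we use \eqref{eq:crude}. There $\tilde\fn\le C(\fn+g_j^2)$, which has negligible integral by \eqref{eq:local}, while $w$ and its derivatives are at most $Ce^{2\mu\lambda\tau}$. All these errors are negligible for small $\mu$, proving the claim. We fix $\mu\le\beta/4$ so small that Theorem~\ref{thm:PW} applies with $c=c_j$, and that \eqref{eq:diff} also holds for $\hat w=e^{4\mu(X-Z_j)}\vartheta(X-\lambda\tau)$.

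\emph{Step 2: $\cN$ becomes small.} Apply \eqref{eq:diff} to $\hat w$ and the shear flow. The right side is bounded, and $\int\hat w\fp\le e^{C\ell}$ at $\tau=K\ell$. After increasing $K$, we therefore have $\int\hat w\fp\le C$. At a given time, take the wave with parameters $(c_j,Z_j(\tau))$ as reference. By \eqref{eq:triangle} and \eqref{eq:Theta},
\[
 \int\hat w\tilde\fp\,dX\le C,\qquad\tilde\fp^{1/2}\le\eps\fd^{1/2}+|b-Q_{c_j}(\cdot-Z_j)|+o(1).
\]
For fixed $R$, Proposition~\ref{prop:orbital} shows that $\{|X-Z_j|\le R\}$ contributes $o(1)$ to $\int w\tilde\fp$. Its complement contributes at most $Ce^{-2\mu R}$. Hence $\cN=o(1)$. By \eqref{eq:pyth}, the heights of this wave and of any minimiser are $o(\eps^2)$-close in $L^2(w\,dX\,dr)$. So \eqref{eq:Theta} shows that minimisers have $c=c_j+o(1)$ and $Z=Z_j+o(1)$.

\emph{Step 3: contraction.} We claim that there is $T_1$, independent of $\delta$, such that for small $\delta$
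\begin{equation}\label{eq:contract}
 \cN(\tau+T_1)\le\tfrac12\cN(\tau)+e^{-\kappa_1\tau}\qquad\text{for }K\ell\le\tau<\tau^*-T_1 .
\end{equation}
Fix $T_1$, and suppose that this fails at times $\tau_n$ for a sequence with $\delta_n\to0$. Put $\cN_n=\cN(\tau_n)+e^{-\kappa_1\tau_n}\to0$. Shift $\tau_n$ to $0$, take a minimiser at that time as reference, and use the coordinate $Y=X-Z(\tau)$. By \eqref{eq:diff} and Gr\"onwall's inequality,
\begin{equation}\label{eq:gronwall}
 \sup_{[0,T_1]}\int w\tilde\fp\,dY+\int_0^{T_1}\!\!\int w\tilde\fd^\circ\,dY\,d\tau\le C(T_1)\cN_n^2 .
\end{equation}
On any bounded $Y$-interval, all points are clean for large $n$, and $w\to e^{2\mu Y}$. By \eqref{eq:scaled} and \eqref{eq:linamp}, locally in $Y$,
\begin{itemize}
\item $\tilde a/\cN_n$ is bounded in $L^\infty L^2$, and its time derivative is bounded in $L^2H^{-3}$;
\item $\tilde b/\cN_n$ is bounded in $L^2H^1$, and $(\tilde a-\tilde b)/\cN_n\to0$ in $L^2L^2$;
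\item $\tilde R_1/\cN_n$ and $\tilde R_2/\cN_n$ tend to zero in $L^2L^1$.
\end{itemize}
For the terms $C\tilde\fn$ in \eqref{eq:linamp}, we have used here that $\tilde\fn=O(\cN_n^2)$ in $L^\infty L^1_{\rm loc}$. This follows from Lemma~\ref{lem:elliptic} with the weight $e^{-|Y|/\eps}$, which is at most $Cw$ on $X\le\lambda\tau$, and is $o(\cN_n^2)$ elsewhere.

Along a subsequence, then, $\tilde a/\cN_n\to q$ in $C([0,T_1];H^{-1}_{\rm loc})$ and $\tilde b/\cN_n\to q$ in $L^2L^2_{\rm loc}$. The limit solves \eqref{eq:lin} with $c=c_j$, and $\|q(0)\|_{L^2_\mu}\le2$. As $q\in L^\infty L^2_\mu$ and $q_Y\in L^2L^2_\mu$, Duhamel's formula for the constant-coefficient part identifies it with the semigroup solution. Let $k_0,k_1,q^\flat$ be given by Theorem~\ref{thm:PW}.

Now change the reference flow to the wave with speed $c+k_1\cN_n$ and initial centre $Z(0)-k_0\cN_n$. By \eqref{eq:triangle} and \eqref{eq:Theta}, the new $\tilde\fp$ satisfies $\int w\tilde\fp\le C\cN_n^2$ at time $0$, with $C$ independent of $T_1$. The preceding argument applies again, and \eqref{eq:Theta} shows that the new limit is $q^\flat$.

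We integrate \eqref{eq:diff} for the new reference flow. On bounded $Y$-intervals we use $\tilde\fp\le\tilde b^2+2\eps^2\tilde\fd$. Outside them we use \eqref{eq:gronwall} and the decay of $g_j$. This gives
\[
 \limsup_{n\to\infty}\frac1{\cN_n^2}\int w\tilde\fp\,\Big|_{\tau=T_1}\le Ce^{-\kappa T_1}+C\int_0^{T_1}e^{-\kappa(T_1-\tau)}\|q^\flat(\tau)\|_{L^2_\mu}^2\,d\tau\le Ce^{-\kappa'T_1},
\]
where $C$ and $\kappa'>0$ do not depend on $T_1$ or on the sequence. If $T_1$ was chosen so that the right side is less than $\frac14$, we have a contradiction. This proves \eqref{eq:contract}.

Iterating \eqref{eq:contract} gives $\cN(\tau)\le Ce^{-\kappa(\tau-K\ell)}$, so $\cN$ is negligible. The last assertion follows from \eqref{eq:diff} and Gr\"onwall's inequality.
\end{proof}

\subsection{Decay in the whole upstream region}

We now treat the waves one at a time, starting from the fastest.

\begin{prop}\label{prop:decay}
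There are constants $\alpha_1,\Lambda>0$ and quiet speeds
\[
 \Lambda+1=\lambda_1>c_1>\lambda_2>\dots>c_N>\lambda_{N+1}>\gamma
\]
with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $\int e^{\alpha_1(X-\Lambda\tau)}\fn\,dX\le C\eps^{-3}$ for all $\tau\ge0$.
\item $\int_{\lambda_{j+1}\tau}^{\lambda_j\tau}\tilde\fp\,dX$ is negligible, where the reference flow is a minimiser in Lemma~\ref{lem:decay} with $\lambda=\lambda_j$.
\item $\int_{3\gamma\tau/4}^{\lambda_{N+1}\tau}\fp\,dX$ is negligible.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha_1=\min(\alpha,\alpha_0)$. Since $m\le C$, \eqref{eq:kato} shows that $\int e^{\alpha_1(X-\Lambda\tau)}\fp\,dX$ is non-increasing for large $\Lambda>c_1$. So (a) follows from (ii) and Lemma~\ref{lem:elliptic}, and $\lambda_1$ is quiet.

Suppose that $\lambda_j$ is quiet, and let $e^{-2\kappa\tau}$ bound the weighted integrals in Lemma~\ref{lem:decay}. Choose $\kappa'>0$ so small that $w\ge e^{-\kappa\tau}$ on $[(c_j-2\kappa')\tau,\lambda_j\tau]$, and that $c_j-2\kappa'$ exceeds $c_{j+1}$ (or $\gamma$, if $j=N$). Then the integral of $\tilde\fp$ over this interval is negligible. Put $\lambda_{j+1}=c_j-\kappa'$. This gives (b), and $\lambda_{j+1}$ is quiet because $\fp\le2\tilde\fp+Cg_j^2$.

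For (c), use the shear flow as reference and $w=e^{\mu(X-\gamma\tau/2)}\vartheta(X-\lambda_{N+1}\tau)$ with $\mu$ small. By \eqref{eq:bsmall}, $m=o(1)$ on the support of $w$ for $\tau\ge K\ell$. So $\mathfrak j\le0$ for $X<\lambda_{N+1}\tau$, and the remaining unit interval gives a negligible contribution, as before. Therefore $\int w\fp\,dX\le e^{C\ell}$ for $K\ell\le\tau<\tau^*$. As $w\ge e^{\mu\gamma\tau/4}$ on the interval in (c), the claim follows.
\end{proof}

\section{Particle paths}\label{sec:paths}

\subsection{The wall layers stay clean}

A particle in the core passes each wave in a time of order $\eps^{-1}$, which is too short for it to move far vertically. Between the waves, the vertical velocity is exponentially small.

\begin{prop}\label{prop:clean}
We have $\tau^*=\infty$.
\end{prop}
\begin{proof}
Particles move according to $dX/d\tau=\eps^{-2}u$ and $dy/d\tau=\eps^{-3}v$. In the core, $u\le-\kappa$. In the wall layers on the line $X=\gamma\tau-\ell$, \eqref{eq:wall} and \eqref{eq:bsmall} give $\eps^{-2}u\le o(1)<\gamma$. So no particle enters $\mathcal R$, and a particle in $\mathcal R$ has been there since time zero.

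Put $Z_0=0$ and $R=\min_{0\le j\le N}|X-Z_j(\tau)|$. We claim that, in $\mathcal R$ and for $\tau<\tau^*$,
\begin{equation}\label{eq:v}
 |v|\le e^{-\kappa R}\qquad\text{whenever }R\ge K\ell .
\end{equation}
At such a point $X\ge R$. By Lemma~\ref{lem:elliptic} it is enough to bound $\int_{X-1}^{X+1}\fn$ by $C\eps^{-3}e^{-\kappa R}$. If $X\ge\lambda_1\tau$, then $X-\Lambda\tau\ge R/\lambda_1$, and Proposition~\ref{prop:decay}(a) gives this bound. Otherwise $\tau\ge R/\lambda_1$, and $X\ge4\gamma\tau/5$ if $K$ is large. For a small constant $\kappa'$, the interval of radius $1+\kappa'R$ about $X$ then lies to the right of $3\gamma\tau/4$, at distance at least $R/2$ from every $Z_j$. By Proposition~\ref{prop:decay} and $\fp\le2\tilde\fp+Cg_j^2$, the integral of $\fp$ over it is at most $Ce^{-\kappa R}$. Now \eqref{eq:local} proves \eqref{eq:v}.

Follow a particle during an interval of times less than $\tau^*$ in which it lies both in $\mathcal R$ and in the core. Each $X-Z_j$ decreases at a rate of at least $\kappa\eps^{-2}$. By \eqref{eq:v} and the bound $|v|\le C\eps^{6/5}$, the total variation of its height is at most
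\[
 C\eps^{-1}\Big(\eps^{6/5}K\ell+\int_{K\ell}^\infty e^{-\kappa R}\,dR\Big)\le C\eps^{1/10}<d .
\]
So no particle in $\mathcal R$ has moved from distance $3d$ to distance $2d$ from a wall. By (iii), for $\tau<\tau^*$ we have $\zeta=0$ in $\mathcal R$ within distance $2d$ of the walls. This also holds at $\tau=0$. Since $v$ is bounded and no particle enters $\mathcal R$, all points of $\mathcal R$ remain clean for a further time which does not depend on $\tau$. Hence $\tau^*=\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $j$. For each integer $k\ge K\ell$, let $(c^k,Z^k)$ be the parameters of a minimiser in Lemma~\ref{lem:decay} at time $k$. At time $k+1$, the integral $\int w\tilde\fp$ is negligible both for $(c^k,Z^k+c^k)$ and for $(c^{k+1},Z^{k+1})$. By \eqref{eq:pyth}, the corresponding functions $\Theta$ have a negligible difference in $L^2(w\,dX\,dr)$. Since $Q_c'$ and $\partial_cQ_c$ are linearly independent, \eqref{eq:Theta} shows that $(c,Z)\mapsto\Theta(c,\cdot-Z)$ is uniformly bi-Lipschitz into this space near $(c_j,Z_j)$. Therefore
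\[
 |c^{k+1}-c^k|+|Z^{k+1}-Z^k-c^k|\le Ce^{-\kappa k},
\]
with the same $\kappa$ as in the proof of Proposition~\ref{prop:decay}(b). It follows that $c^k\to c_j^+=c_j+o(1)$ and $Z^k-c_j^+k\to Z_j^+$, both at this rate. Put $s_j=\eps^2c_j^+$ and $x_j=Z_j^+/\eps$. By \eqref{eq:triangle} and the last assertion of Lemma~\ref{lem:decay}, Proposition~\ref{prop:decay}(b) holds with this fixed wave as reference.

The vorticity perturbation of the $j$th wave has negligible $L^1$ norm outside $[\lambda_{j+1}\tau,\lambda_j\tau]$. Proposition~\ref{prop:decay}, the second inequality in \eqref{eq:triangle} and Cauchy--Schwarz now show that, for the function $\psi$ in the theorem, the $L^1$ norm of $\Delta\psi$ over $\{X>3\gamma\tau/4\}$ is negligible. Since $|\Delta\psi|\le N+1$, \eqref{eq:green} shows that $\|\nabla\psi\|_{L^1\cap L^\infty(S_t)}$ is negligible too. As $t\ge\eps^{-4}$ implies $\tau\ge K\ell$, this proves \eqref{eq:conv}. Finally, the $j$th wave has impulse $\eps^3(M_j^0+o(1))$, while $P=\eps^3(\sum_jM_j^0+o(1))$.
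\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Take a sequence of admissible data $\omega_0^n$ with $\int p[H^s]\,dx\to0$. By Proposition~\ref{prop:waves}(c) and \eqref{eq:triangle}, the integral in (i) with $f=A^s$ is $O(\eps^7)$ for large $n$. So, if $s$ is small, Theorem~\ref{thm:main} applies with $f_*=Q_1(X-\tau)$ and $\delta=\delta_0$. Let $(s^n,x^n)$ be the resulting parameters.

By compactness of flows with a common log-Lipschitz modulus, and by uniqueness, $\omega^n(t)$ converges to the vorticity of $\Phi^s(x-st,y)$ in $L^1_{\rm loc}$, locally uniformly in $t$. We pass to the limit in \eqref{eq:conv} at fixed $t$. If $|x^n|\to\infty$ along a subsequence, we find that $\nabla\Phi^s(\cdot-st)\to0$ on $S_t$ as $t\to\infty$, which is false. If $(s',x')$ is a limit point, then
\[
 \|\nabla\Phi^s(\cdot-st)-\nabla\Phi^{s'}(\cdot-s't-x')\|_{L^\infty(S_t)}\to0\qquad\text{as }t\to\infty,
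\]
which forces $(s',x')=(s,0)$. Hence $(s^n,x^n)\to(s,0)$.

Let $H=H^{s^n}(\cdot-s^nt-x^n)$. By \eqref{eq:pyth},
\[
 \int p[H]\,dx=P(\omega^n_0)-\frac12\int\!\!\int_0^1(H_r-h_r)^2\,dr\,dx-\int\!\!\int_0^1(\bar h_r-H_r)(H_r-h_r)\,dr\,dx .
\]
The first two terms on the right are independent of $t$, and their difference tends to zero. For the last, note that $\int|\bar h_r-H_r|\,dr\le\int|\Delta\psi|\,dy$ and that $H_r-h_r$ decays exponentially. By \eqref{eq:conv}, this term tends to zero as $t\to\infty$, uniformly in $n$. It also tends to zero as $n\to\infty$, uniformly for bounded $t$. Therefore $\sup_{t\ge0}\int p[H]\,dx\to0$. By \eqref{eq:triangle} we may replace $H^{s^n}$ by $H^s$, and negative times follow by symmetry.
\end{proof}

\begin{rk}\label{rk:MSW}
For the profile \eqref{eq:tent}, reversing the velocity of a solution in \cite[Theorem 1.1]{MSW} gives a travelling wave of \eqref{eq:euler}, whose speed $s$ is their small parameter. By \cite[Sections 4.2--4.3]{MSW}, its rescaled interface converges to $Q_1$ in $C^1$. The interface and its slope decay exponentially, uniformly in $s$, since they come from a homoclinic orbit of a uniformly hyperbolic saddle. So Theorem~\ref{thm:main} applies with $\eps=\sqrt s$, with small $\alpha$, and with $f$ the rescaled interface. A travelling wave of speed $s$ which satisfies \eqref{eq:conv} is a translate of $\Phi^s$, and since both waves are even they coincide.
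\end{rk}

\appendix
\section{Proof of Proposition~\ref{prop:waves}}

We use streamlines as coordinate lines in the core, as in the classical Dubreil-Jacotin transformation, and Eulerian coordinates near the walls. Let $V(z)=U(z)+s$. For an unknown $f(x,z)$ vanishing at $z=0,1$, put
\[
 f_1=(1-\chi)f/V,\qquad f_2=\chi f,\qquad y=z+f_1,\qquad\Psi(x,y)=\Psi_0(z)+sz-f_2 .
\]
We require $\Delta\Psi=U'(z)$. Each curve $z=h_r$ is then a level line of $\Psi$, so $\Phi=\Psi_0(y)+sy-\Psi$ is a travelling wave with $H_r=h_r+f(x,h_r)/V(h_r)$. In the new coordinates
\[
 (1+f_{1z})\Delta\Psi=\partial_x\big((1+f_{1z})\Psi_x\big)+\partial_z(\Psi_y-f_{1x}\Psi_x),
\]
and the equation becomes
\begin{gather*}
 -f_{xx}-f_{zz}-\frac\nu Vf+\partial_xJ_1+\partial_zJ_2=0,\qquad J_1=f_{1x}f_{2z}-f_{1z}f_{2x},\\
 J_2=\frac{f_{1z}(f_{2z}+Vf_{1z})+f_{1x}^2(V-f_{2z})}{1+f_{1z}}+f_{1x}f_{2x}.
\end{gather*}
Let $\mu=\sqrt s$ and $X=\mu x$. Write $f=s(A(X)U(z)+w(X,z))$ with $\int wU\,dz=0$, and $J_i=s^2j_i$. With $L$ as in \eqref{eq:gap}, the equation is equivalent to
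\begin{gather}
 -IA_{XX}+\int\frac{AU+w}V\,d\nu+\mu\partial_X\int_0^1Uj_1\,dz-\int_0^1U'j_2\,dz=0,\label{eq:A1}\\
 (L-\mu^2\partial_X^2)w=-s\Big(\nu\,\frac{AU+w}{UV}+\mu\partial_Xj_1+\partial_zj_2\Big)\quad\text{modulo multiples of }U .\label{eq:A2}
\end{gather}
When $\mu=0$ and $w=0$ we have $j_2=-A^2\chi\chi'U'$. Then \eqref{eq:A1} reads $-IA_{XX}+A-\frac\sigma2A^2=0$, which is solved by $Q_1$.

\emph{A linear estimate.} Let $k$ be complex, with $|\operatorname{Im}k|$ small. Let $F_0,F_1,F_2$ be bounded functions of $z$, with $F_0$ continuous. By \eqref{eq:gap}, there is a unique $w\in H_0^1$, orthogonal to $U$, and a unique number $\lambda$, such that
\[
 (L+k^2)w=\nu F_0+ikF_1+\partial_zF_2+\lambda U .
\]
Testing against $U$ gives $|\lambda|\le C(1+|k|)\sum_i\|F_i\|_{L^\infty}$. We claim that
\begin{equation}\label{eq:resolvent}
 \|w_z\|_{L^\infty}+|k|\|w\|_{L^\infty}\le C\sum_i\|F_i\|_{L^\infty}.
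\end{equation}
For bounded $k$, this follows from the $H^1$ bound by integrating the equation once. For large $|k|$, the Dirichlet Green function $G_k$ of $k^2-\partial_z^2$ satisfies
\[
 |k||G_k|+|\partial_zG_k|+|\partial_{z'}G_k|+|k|^{-1}|\partial_z\partial_{z'}G_k-\delta(z-z')|\le Ce^{-|k||z-z'|/2}.
\]
This gives \eqref{eq:resolvent} with an extra term $C\|w\|_{L^\infty}$, which can be absorbed. The function $k\partial_kw$ solves a problem of the same form, with right side $ik(F_1+2ikw)$. So it also satisfies \eqref{eq:resolvent}, and likewise so does $(k\partial_k)^2w$.

\emph{The fixed point.} Fix $0<\beta_0<I^{-1/2}$. Let $\mathcal A$ be the completion of $C_c^\infty(\R;L^\infty(0,1))$ in the norm
\[
 \|F\|=\sum_\pm\int_\R(1+k^2)\,\|\hat F(k\pm i\beta_0,\cdot)\|_{L^\infty}\,dk,
\]
where $\hat F$ is the Fourier transform in $X$. This norm controls $e^{\beta_0|X|}|\partial_X^iF|$ for $i\le2$. The space is an algebra, by Young's inequality and the identity $F=\sech(\beta_0X)\cosh(\beta_0X)F$. Bounded holomorphic multipliers on a neighbourhood of the strip $|\operatorname{Im}k|\le\beta_0$ act boundedly on it.

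Our unknown is $\Upsilon=(A,w_1,w_2)$, where $w_1$ and $w_2$ stand for $\mu w_X$ and $w_z$, and $w=\int_0^zw_2$. We require $A,A_X,w_1,w_2\in\mathcal A$, with $A,w_2$ even and $w_1$ odd in $X$. On bounded sets, $j_1$ and $j_2$ are analytic functions of $\Upsilon$ and of small $\mu$, with values in $\mathcal A$. Invert $1-I\partial_X^2$ in \eqref{eq:A1}, and solve \eqref{eq:A2} using \eqref{eq:resolvent} at frequency $\mu k$. This gives an equation $\Upsilon=\mathcal T_\mu(\Upsilon)$. On bounded sets, $\mathcal T_\mu=\mathcal T_0+O(\mu)$ in $C^1$, and $\mathcal T_\mu$ is $C^1$ in $\mu>0$ with $\mu\partial_\mu\mathcal T_\mu=O(\mu)$. Its last two components are $O(s)$.

The point $(Q_1,0,0)$ is fixed by $\mathcal T_0$. There, $1-D\mathcal T_0$ is triangular, and its only non-trivial diagonal entry is $1-(1-I\partial_X^2)^{-1}\sigma Q_1$. The operator $L_1=1-I\partial_X^2-\sigma Q_1$ has kernel spanned by the odd function $Q_1'$. It is therefore invertible on even functions in Sobolev spaces with weight $\cosh(\beta_0X)$. So the diagonal entry has the bounded inverse $F\mapsto F+L_1^{-1}(\sigma Q_1F)$. The implicit function theorem gives a fixed point, $C^1$ in $\mu>0$, with
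\[
 \Upsilon=(Q_1,0,0)+O(\mu),\qquad\mu\partial_\mu\Upsilon=O(\mu),\qquad(w_1,w_2)=O(s).
\]

\emph{The estimates.} Since $\eta_r=(AU(h_r)+w(X,h_r))/(U(h_r)+s)$, we obtain (c) with $A^s=A$. Next, $f$ and $f_z$ are $O(se^{-\beta_0|X|})$, and each of the first two $x$-derivatives gains a factor $\mu$. In particular the change of variables is bi-Lipschitz. We have
\[
 \Phi_x=-\Psi_x=\frac{f_x-J_1}{1+f_{1z}},\qquad\Psi_y=V(z)-\frac{f_z-U'f_1}{1+f_{1z}},\qquad\Phi_y=V(z+f_1)-\Psi_y .
\]
These formulas give the bounds on $\nabla\Phi$ and $\Phi_x$ in (a). In the wall layers $U$ is affine, so $\Phi_y=f_z+O(s^2)$, which gives (b).

Finally, $\Psi\in W^{2,2}_{\rm loc}$ because $\Delta\Psi$ is bounded. Differentiating the formulas for $\Psi_x$ and $\Psi_y$ in $x$ at fixed $z$ shows that $\Psi_{xx}+f_{1x}\Psi_{xy}$ and $\Psi_{xy}+f_{1x}\Psi_{yy}$ are $O(s^{3/2}e^{-\beta_0|X|})$. Together with $|\Psi_{xx}+\Psi_{yy}|\le1$ and the bound on $f_{1x}$, this shows that all second derivatives are bounded, and that $\nabla\Psi_x=O(s^{3/2}e^{-\beta_0|X|})$. This completes (a). \qed

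\end{document}
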